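# Low temperature stochastic Ising model and vicinal interfaces: the Lifshitz bound in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the Ising model in a cube of side $L$ in $\mathbb Z^d$ with "$+$" boundary conditions. For every $d\ge2$ and every fixed, sufficiently low temperature, we prove that the mixing time is at most $L^{2+o(1)}$, the order predicted by Lifshitz. The proof sweeps the cube with an equilibrium interface made of well separated steps. We show that this interface can be translated by a fraction of the lattice spacing through single spin flips, with an error smaller than any power of $L$.

## 1. Introduction

How long does a droplet of one phase survive inside the other? For the stochastic Ising model below the critical temperature, Lifshitz [Li] argued that its boundary moves by mean curvature. A droplet of diameter $L$ should then disappear in a time of order $L^2$, and this should be the mixing time in a cube of side $L$ with "$+$" boundary conditions.

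At zero temperature, the upper bound was proved up to logarithms for $d=3$ by Caputo, Martinelli, Simenhaus and Toninelli [CMST], and for $d\ge4$ by Lacoin [La]. These proofs rely on the exact solution of the dimer model. They extend to $\beta\ge C\log L$, where thermal excitations are absent.

At fixed temperature much less is known. For $d=2$, the bounds $\exp(L^{\epsilon})$ of [MT] and $L^{O(\log L)}$ of [LMST] were recently improved by Ganguly and Gheissari [GG] to $L^{C_\beta}$, for all $\beta>\beta_c$. For $d\ge3$, the published upper bounds known to us are at least exponential in $L$ (see [Su]). In the opposite direction, the logarithmic Sobolev constant is at least $L^{2-o(1)}$ [BM].

Here we obtain the exponent $2$ at fixed low temperature in every dimension. As in [CMST], we compare the dynamics with a simpler evolution. Ours is an equilibrium interface, held by a magnetic field of size about $1/L$ and translated at speed about $1/L$. The comparison works if an infinitesimal translation can be realized by spin flips at almost bounded rates. A lattice has no infinitesimal translations, and the work consists in producing approximate ones. There are three ingredients.

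1. The interface is *vicinal*: it meets each two-dimensional layer along one curve, called a step, and neighbouring steps are far apart. Staggered layers were also used in [La]. We control the steps by applying the four functions theorem to translates of the measure, with no cluster expansion.
2. A step is soft, so noisy observations of its height make correlations decay. Conditional expectations are then analytic in the position of the field, in a wide complex domain. They are also periodic, hence almost constant. This is the approximate continuous symmetry.
3. The same softness, with reflection positivity, shows that the steps resist bending. This provides the driving force.

We borrow cluster swapping from van den Berg [vdB] and Sheffield [Sh]. That submodularity and shift invariance imply convexity is due to Murota [Mu]. The Gaussian observations are in the spirit of Eldan [El]. Poincaré inequalities with a small additive error are also central in [GG]. For the equilibrium theory of tilted interfaces in $d=3$, see [LL].

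## 2. Model and preliminaries

The Ising measure with field $H$ on a graph gives $\sigma$ the weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_xH_x\sigma_x)$. Let $\pi^+$ be the measure on $\Lambda=\{-L,\dots,L\}^d$ with zero field and "$+$" boundary conditions. The Glauber dynamics has generator
$$\mathcal Lf=\sum_{x\in\Lambda}\big(\pi^+(f\mid\sigma_y,\,y\ne x)-f\big)$$
and semigroup $P_t$. The mixing time $T_{\rm mix}$ is the first time at which, from every initial state, the variation distance from $\pi^+$ is at most $1/(2e)$.

### 2.1. Monotonicity and comparison

A *test function* is an increasing function $f$ of the spins in $\Lambda$ with $|f|\le1$. The semigroup preserves test functions. Let $\nabla_xf\geq 0$ be the change of $f$ when $\sigma_x$ goes from $-$ to $+$, and put $I_\nu(f)=\sum_x\nu(\nabla_xf)$.

Let $\nu$ be an Ising measure on a graph containing $\Lambda$. Then $\nu(\mathcal Lf)=\sum_x\nu[(p^+_x-p^\nu_x)\nabla_xf]$, where $p_x^+$ and $p_x^\nu$ are the conditional probabilities of a "$+$" at $x$ under the two measures. If the field of $\nu$ is at most $-h<0$ on $\Lambda$, this gives
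$$\nu(\mathcal Lf)\ge c\min(h,1)\,I_\nu(f).\tag{2.1}$$

**Lemma 1.** If $\dot\nu_t(f)\le\nu_t(\mathcal Lf)+e(t)$ for all test functions, then $\nu_T(f)\le\nu_0(P_Tf)+\int_0^Te$ for all test functions. The analogous lower bound also holds.

*Proof.* Differentiate $\nu_t(P_{T-t}f)$. ∎

### 2.2. Two correlation inequalities

**The $2M$ functions theorem** [RS, AK]. Let $f_j,g_j$, $j\le M$, be nonnegative functions on a finite product of chains. Suppose that $\prod_jf_j(\sigma^j)\le\prod_jg_j(\sigma^{(j)})$ for all $\sigma^1,\dots,\sigma^M$, where $\sigma^{(1)}\le\dots\le\sigma^{(M)}$ is the coordinatewise rearrangement. Then $\prod_j\sum f_j\le\prod_j\sum g_j$. For $M=2$ this is the four functions theorem [AD].

**Reflection** (after [MM]). Suppose the graph is symmetric under a reflection through bonds, and the field at each site on the right is at least the field at its mirror image. Fix some pairs of mirror sites, read from left to right. Then
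$$\mathbb P(\text{at least $j$ pairs read }(+,-))\le\mathbb P(\text{at least $j$ pairs read }(-,+)).\tag{2.2}$$
Indeed, given all the sums of mirror spins, the nonzero differences form a ferromagnet in a nonnegative field.

## 3. Results

**Theorem 1.** For every $d\ge2$ there is $\beta_0(d)$ such that, for every $\beta\ge\beta_0(d)$ and $\epsilon>0$,
$$T_{\rm mix}\le C(d,\beta,\epsilon)\,L^{2+\epsilon}\qquad\text{for all }L\ge1 .$$

**Remark 1.** The threshold $\beta_0$ does not depend on $\epsilon$, so $T_{\rm mix}\le L^{2+o(1)}$ at each fixed $\beta\ge\beta_0$.

We prove only the upper bound. We also leave open the removal of the factor $L^{o(1)}$ and the extension to all $\beta>\beta_c$.

Section 4 deduces Theorem 1 from three equilibrium statements. Sections 5 and 6 study the interface. The three statements are proved in Sections 7–9.

**Notational conventions.** Throughout, $L$ is large and integer parts are omitted. We set
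$$\lambda=\log L,\quad\delta=\frac1{20d^2},\quad\ell=\lambda^{1+\delta},\quad m=\lambda^{3\delta},\quad m_0=(\log\lambda)^2,\quad\Theta=e^{\lambda^\delta}.$$
Every power of $\Theta$ is $L^{o(1)}$. A probability is *negligible* if it is at most $e^{-c\ell}$. We write *w.o.p.* for "outside a negligible event". Union bounds over $e^{o(\ell)}$ events preserve this notion.

We fix constants $\eta\ll\eta_1\ll1$ depending only on $d$, and then choose $\beta_0$. Constants $C_d$ do not depend on $\beta$. Constants $c,C$ may depend on everything except $L$.

## 4. The mixing time (upper bound)

### 4.1. A basic tool: a confined vicinal interface

Fix a small $\varepsilon>0$ and let
$$A=L^\varepsilon,\qquad k=L^{1+d\varepsilon},\qquad\kappa=k^{-2}L^{-2\varepsilon},\qquad P=4L^{d+10}.$$
Take $Q\in[10L,20L]$ divisible by the slab width $W=L^{o(1)}$ of Section 6.2. Let $\mathbb G$ be the quotient of $\mathbb Z^d$ by the vectors $Pe_1$ and $Q(e_{j+2}+A^je_2)$, $1\le j\le d-2$. The *height* of a site is $z(x)=x_2-\sum_jA^jx_{j+2}$.

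Fixing $x_3,\dots,x_d$ gives a *layer*, which is a cylinder $\mathbb Z_P\times\mathbb Z$. There are $n=Q^{d-2}$ layers. We draw $e_1$ pointing east and $e_2$ north, and write $\tau$ for translation by $e_2$.

For $g:\mathbb Z_P\to\mathbb R$, let $\mu_g$ be the Ising measure on $\mathbb G$ with field
$$H_x=\kappa\,\big(g(x_1)-z(x)\big).$$
Almost surely $\sigma_x=-\operatorname{sgn}z(x)$ at all but finitely many sites. Finite-volume inequalities apply to $\mu_g$ by truncation. Note that $\tau\mu_g=\mu_{g+1}$, and that translations preserving $x_1$ and $z$ permute the layers and preserve $\mu_g$.

For $b\ge k$, let $g_b$ be the odd function, symmetric about $P/4$, which equals $k\min(i/b,1)$ for $0\le i\le P/4$. Write $\mu^\theta=\mu_{\theta+g_k}$.

We place $\Lambda$ in $\mathbb G$ with centre $(-k,-k/3,0,\dots,0)$, and let $\Lambda'$ be the concentric cube of twice the side. The height varies by $o(k)$ on $\Lambda'$.

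**Theorem 2.** For every $N$ and large $L$ there is a $1$-periodic function $e\ge0$ with $\int_0^1e\le L^{-N}$ such that, for all $\theta$ and all test functions $f$,
$$\partial_\theta\mu^\theta(f)\le L^\varepsilon I_{\mu^\theta}(f)+e(\theta).$$

The next statement says that the interface does not follow $g_k$. At the foot of the ramp, the "$+$" phase extends into the region of negative field.

**Proposition 1.** Let $\theta_1=k/10$. Under $\mu^{\theta_1}$, w.o.p. every connected set of "$-$" spins in $\Lambda'$ has diameter at most $\ell$.

The last statement concerns the pure phase. Put $h_0=\kappa k=o(1/L)$.

**Lemma 2.** Let $\nu$ be an Ising measure on $\Lambda'$ with "$+$" boundary conditions, and let $|h|\le h_0$. Suppose each site is either pinned to $+$, or has field $h$, or is *special* and has a field at least $h$. Suppose special sites are at mutual distance at least $\lambda^2$. Then, for test functions $f$,
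$$\operatorname{Cov}_\nu(f,\sigma_x)\le L^{1/2}\sum_{y\text{ unpinned},\ |y-x|\le\lambda^2}\nu(\nabla_yf)+L^{-2d-2}.$$

### 4.2. Proof of Theorem 1 (assuming Theorem 2, Proposition 1 and Lemma 2)

For $\theta\le\theta_1$, the field of $\mu^\theta$ on $\Lambda$ is at most $-h(\theta)$, where $h(\theta)=\kappa(k/2+\theta_1-\theta)$. At $\theta_0=-\lambda^2/\kappa$, all spins in $\Lambda$ are "$-$" w.o.p. Increase $\theta$ from $\theta_0$ to $\theta_1$ at speed $cL^{-\varepsilon}\min(h(\theta),1)$. This takes a time
$$T_1\le CL^\varepsilon\lambda^2/\kappa\le L^{2+(2d+4)\varepsilon}.$$
By (2.1), Theorem 2 and Lemma 1, $P_{T_1}f(-)\ge\mu^{\theta_1}(f)-L^{-d-1}$.

At $\theta_1$ the field on $\Lambda'$ is at least $-h_0$. Condition on the exterior of $\Lambda'$ and on the "$-$" clusters touching its boundary. Proposition 1 shows that, up to a negligible error, $\mu^{\theta_1}$ dominates on $\Lambda$ the measure on $\Lambda'$ with "$+$" boundary conditions and field $-h_0$.

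We deform this measure into $\pi^+$. Split $\Lambda'\setminus\Lambda$ into $\lambda^{2d}$ sets of $\lambda^2$-separated sites. On each set in turn, raise the field to $\lambda^2$ at speed $h_0L^{-0.6}$, and then pin the sites at a negligible cost. Finally let the field $h$ in $\Lambda$ evolve by $\dot h=-hL^{-0.6}$ for a time $L$.

By Lemma 2 and (2.1), Lemma 1 applies with total error $O(L^{-d-1})$. The additional time is less than $L^2$. Thus $P_Tf(-)\ge\pi^+(f)-CL^{-d-1}$ for $T=T_1+L^2$.

For the "$+$" initial state, start with all sites pinned. Release those of $\Lambda$ in the same way, down to the field $+h_0$, and then remove the field. Inequality (2.1) is now reversed, and we get $P_Tf(+)\le\pi^+(f)+CL^{-d-1}$.

Take $f=\sigma_x$ and sum over $x$. The monotone coupling has coalesced by time $T$ with probability $1-O(1/L)$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

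## 5. Estimates on the steps of the interface

Let $M_i=\sum_{x:x_1=i}(\sigma_x+\operatorname{sgn}z(x))$. Identify a number with the corresponding constant profile, and define
$$Z(g)=e^{-\kappa n\sum_ig(i)^2}\,\mu_0\big(e^{\kappa\sum_ig(i)M_i}\big),\qquad\Phi(g)=\frac1P\sum_i\log Z(g(i))-\log Z(g).$$
Translation by $e_2$ adds $2n$ to each $M_i$. Hence $\partial_\theta\log Z(\theta+g)$ is $1$-periodic.

A profile is *admissible* if it has the form $g=\theta+ag_b$, with $\theta,a\in[0,1]$ and $k\le b\le kL^\varepsilon$, and satisfies $\Phi(g)\le nk$. We also allow integer shifts of such profiles, by covariance. Constants are admissible. Section 7 shows that $\theta+g_k$ is admissible.

In Sections 5 and 6, $\mu=\mu_g$ with $g$ admissible. W.o.p. no bond with $|z|>L^4$ is broken, so union bounds involve only polynomially many sites.

### 5.1. Two Peierls bounds

For a finite set $S$ of oriented bonds, let $[S]$ be the event that the spins read $(+,-)$ along each of them.

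**Lemma 3.** Let $v=e_2$ or $v=e_1+e_2$. Suppose the disjoint union of $S$ and $S'$ contains $p$ disjoint pairs of oppositely oriented bonds, the two bonds of each pair differing by a multiple of $v$. Then $\mu[S]\,\mu[S']\le e^{-4\beta p}$.

*Proof.* Translate the measure and both events by $jv$, $1\le j\le M$. The translated fields increase with $j$, because $g$ is $1$-Lipschitz. Take one configuration from each of the $2M$ events and rearrange them coordinatewise. This does not decrease the total field term.

If a bond reads $(+,-)$ in $r$ configurations and $(-,+)$ in $r'$, it is broken in only $|r-r'|$ of the rearranged ones. So the product of the weights increases by a factor at least $e^{4\beta p(M-O(1))}$. The $2M$ functions theorem gives $(\mu[S]\mu[S'])^M\le e^{-4\beta p(M-O(1))}$. Let $M\to\infty$. ∎

**Lemma 4.** Let $S$ be a set of bonds parallel to $e_1$, and let $q=(e^{2\beta}-1)^{-1}$. The probability that all bonds of $S$ are broken is at most

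(a) $e^{\Phi(g)}q^{|S|}$;

(b) $2q^{|S|}$, if $S$ lies within distance $3L^6$ of one of the planes $x_1=\pm P/4$.

*Proof.* We use the transfer operator form of reflection positivity [FILS]. Write $T_a=\mathsf k^{1/2}D_a\mathsf k^{1/2}$. Here $D_a$ is the diagonal weight of a section $\{x_1=i\}$ with $g(i)=a$, and $\mathsf k$ is the positive definite kernel of the bonds between two sections. Forcing $s$ of these bonds to be broken replaces $\mathsf k$ by $\mathsf k^{1/2}O\mathsf k^{1/2}$ with $\|O\|\le q^s$. Hölder's inequality for the $P$ factors in the trace gives (a).

For (b), normalize so that $\|T_a\|=1$. Since $\mathsf k$ has constant diagonal,
$$\operatorname{Tr}T_a\le\operatorname{Tr}D_a/\|D_a\|\le e^{Cn/\kappa}\le\exp(L^{d+2}).$$
Let $T$ and $T'$ correspond to the two flat parts of $g$, of length $p\ge P/4$, with $S$ in the first. By symmetry the partition function is $\zeta(p)$, where $\zeta(j)=\operatorname{Tr}(T^jBT'^pB^*)$ and $B$ is the product over one ramp.

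The sequence $\zeta$ is log-convex, with $\zeta(0)\le\exp(L^{d+2})$ and $\zeta(p)\ge e^{-\Phi(g)}$. Therefore $\zeta(p-7L^6)\le2\zeta(p)$. Bounding the central $7L^6$ factors, with their insertions, in operator norm proves (b). ∎

### 5.2. Contours and clusters

In each layer, the edges dual to broken bonds form closed *contours*, with a fixed splitting rule at vertices of degree four. We orient them with "$+$" on the right. An edge-disjoint family of oriented contours of total length $t$, with total winding zero in each layer, satisfies
$$\mu(\text{the family is present})\le e^{-2\beta t/3}.\tag{5.1}$$
To see this, let $h$ be the number of horizontal edges. The family crosses each column and each diagonal equally often in both directions. Lemma 3 therefore applies with $p=h/2$ for $v=e_2$, and with $p\geq(t-2h)/2$ for $v=e_1+e_2$. One of these is at least $t/6$.

A site is *active* if it belongs to a broken bond inside its layer. *Clusters* are the components of the active sites for $\ell^\infty$-adjacency in $\mathbb G$. Fix a threshold $m_*\in\{m,\lambda^2\}$. A cluster is *small* if it has fewer than $m_*$ sites. A cluster that is not small and has diameter less than $\lambda^2$ is a *satellite*.

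The *hull* of a small cluster or contractible contour is its bounding box enlarged by $2$. A site is *$t$-bad* if it lies in a connected set of $t$ sites such that the small clusters whose hulls meet this set have at least $\eta t$ broken bonds in total. We define *$t$-bad for contours* in the same way, using contractible contours. In both senses:

**(H)** If $x$ is $t$-bad in neither of two configurations, its component in the union of the hulls of both has diameter at most $t$.

Otherwise, follow a chain of hulls from $x$ until it first accounts for $2\eta t$ bonds. A connected set of $C_d\eta t\le t$ sites meets all these hulls.

**Lemma 5.** W.o.p. the following hold.

(a) Each layer has exactly one non-contractible contour, its *step*.

(b) For any fixed $c>0$, no site is $t$-bad, in either sense, with $t\ge c\ell$.

(c) Connected unions of contractible contours have length at most $\ell$. Those attached to an arc of a step with $t\ge\ell$ edges have total length at most $t$.

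(d) If $m_*=\lambda^2$, there are no satellites. If $m_*=m$, then in each ball of radius $\Theta^{16}$ the satellites have at most $\ell$ sites in total, and the $m$-bad sites are covered by $\ell/m$ balls of radius $Cm$.

(e) On an arc of a step with $t\ge\Theta$ edges, at most $t/\lambda$ edges are within distance $\lambda^4$ of an $m_0$-bad site.

*Proof.* The number of non-contractible contours in a layer is odd, and their orientations alternate. So (a) and (c) follow from (5.1), since there are at most $L^CC_d^t$ connected sets of size $t$.

Summing (5.1) over families whose hulls meet a given set of $t$ sites shows that a site is $t$-bad with probability at most $C_d^te^{-\beta\eta t/3}\le e^{-t}$. This gives (b). Sites at mutual distance at least $4(t+m_*)$ have disjoint witnessing families, so $j$ such sites are all $t$-bad with probability at most $e^{-jt}$.

Locating a site in the ball of (d) costs $\Theta^C=e^{o(m)}$, which gives (d). If (e) fails, there are $j=t/\lambda^{10}$ such separated $m_0$-bad sites near the arc. Their successive displacements have total length at most $j\lambda^{11}$, so they can be chosen in $L^C\lambda^{Cj}$ ways. The factor $e^{-jm_0}$ dominates. ∎

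In each layer, let $D$ be the set of sites below the highest non-contractible contour. It is increasing in $\sigma$. Under (a), the spins are "$+$" on $D$ and "$-$" off $D$, except inside contractible contours. By (b), these exceptions fill at most a fraction $\eta$ of any lattice segment of length at least $c\ell$.

### 5.3. The steps are almost graphs

Let $K=2/\eta_1$, $\xi(x)=Kx_1+x_2$ and $u=(-1,K)$. The *rising zone* is $\{|x_1|\le P/4+L^6\}$. Everything below has a mirror version on the other half of the cylinder, with $\xi(x)=Kx_1-x_2$.

**Proposition 2.** W.o.p., $\xi$ increases by at least $t/10$ along every arc of a step that has $t\ge\ell$ edges and lies in the rising zone.

*Proof.* Consider arcs with $t\ge c\ell$ edges, of which $h$ are horizontal, and with displacement $v$.

*Step 1: arcs do not fold.* The two pairings used for (5.1) give at least $(h-|v_1|)/2$ and $(t-2h-|v|_1)/2$ pairs. There are at most $L^C3^t$ arcs. By Lemma 3, w.o.p.
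$$h\le|v_1|+\eta t,\qquad t\le4|v|_1 .\tag{5.2}$$
In particular, a whole step has fewer than $3P/2$ horizontal edges. Two of its points at distance $s\le P/10$ are thus joined by an arc of length at most $4s+c\ell$.

*Step 2: no steep descent.* Call an arc *steep* if $|v_1|\le\eta_1t$. Then $h\le2\eta_1t$ and $|v_2|\ge t/5$. We claim that w.o.p. no steep arc starting in the rising zone goes down. Near the planes $x_1=\pm P/4$, this follows from Lemma 4(b).

Elsewhere, fix $t$ and the starting vertex. Consider the rectangle of width $6\eta_1t$, centred on the vertical line through that vertex, between depths $t/20$ and $3t/20$ below it. Let $\mathcal A$ be the event that such a descending arc exists and that (5.2) and Lemma 5 hold. On $\mathcal A$, no other part of the step meets the rectangle. So its left side is in $D$ and its right side is not. Hence all but $C_d\eta t$ of its rows read $(+,-)$ at their ends.

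By (2.2), the event with $(-,+)$ instead is at least as likely. On that event, w.o.p., most of the right side is in $D$ and most of the left side is not. The step then crosses all but $C_d\eta_1t$ diagonals of the rectangle with an edge pointing north or west. By Step 1, these edges lie on an arc of length at most $C_dt$ with at most $C_d\eta_1t$ horizontal edges.

Every such arc and every descending arc have, respectively, a north edge and a south edge on $t/20$ common diagonals. Summing Lemma 3 over pairs of arcs gives $\mu(\mathcal A)^2\le C_d^te^{-\beta t/5}$ plus a negligible term. This proves the claim.

*Step 3: no backtracking.* Let $s=\eta t$ with $t\ge\ell$. Let $\Delta$ be the difference between the highest points of $D$ in columns $i+s$ and $i$. By monotonicity under translation by $(\pm1,1)$, we have $|\mu(\Delta)|\le s$. By planarity, the step visits the highest point in column $i$ first. Steps 1 and 2 therefore give $\Delta\ge-C_ds$ w.o.p. Thus $|\Delta|\le C_ds$ with probability at least $1/3$.

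Consequently, some fixed arc of length at most $C_ds$, crossing these $s$ columns eastwards, has probability at least $L^{-C}C_d^{-s}$. Pair it, in Lemma 3 with $v=e_2$, with any arc crossing the same columns westwards. That arc has probability at most $L^CC_d^se^{-4\beta s}$. So w.o.p. $v_1\ge-\eta t$ for every arc.

Finally, if $v_1\ge\eta_1t$, then $\xi(v)\ge t$. Otherwise the arc is steep and goes up, and $\xi(v)\ge t/5-K\eta t\ge t/10$. ∎

Thus, up to an error $C\ell$, the set $D$ is the subgraph, in the direction $u$, of a Lipschitz function of $\xi$. In particular:

**(G)** If $x\notin D$, some square of side $ck$ within distance $k/10$ of $x$ is disjoint from $D$.

Let $\bar\sigma_S$ be the mean spin in such a square $S$. Lowering the field of $\mu_g$ by at most $\kappa t$ on $S$ gives a measure that still dominates $\mu_{g-t}$. Integrating in the field and using Chebyshev's inequality,
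$$\mu_g\big(\bar\sigma_S\le\mu_{g-t}(\bar\sigma_S)-1/4\big)\le e^{-\kappa t|S|/4}.\tag{5.3}$$
This is negligible for $t\ge k/10$.

Below height $-3k$ we have $\mu_{g-k}(\bar\sigma_S)\ge0$, by comparison with a constant profile and spin flip symmetry. So w.o.p. every square there meets $D$. By (G) and the symmetric argument, w.o.p.
$$\text{all steps lie in }\{|z|\le4k\}.\tag{5.4}$$

### 5.4. Few steps come close together

**Proposition 3.** For every $N$ there is $k_0$ such that, with probability at least $1-L^{-N}$, no ball of radius $\Theta^{16}$ meets $k_0$ steps.

*Proof.* Fix a ball in the rising half, with centre $x$, and $k_0$ layers meeting it. In the $i$-th layer let $\psi_i=\max\{j:(x_1,x_2)+ju\in D\}$. For $a\in\mathbb Z^{k_0}$ put $p(a)=\mu(\psi\in a+\mathbb Z\mathbf 1)$. Call $a$ *likely* if $p(a)\ge L^{-C}$. We bound $p(a)$ when the coordinates of $a$ differ by at most $C\Theta^{16}$, and we may assume that $a$ is likely.

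*Step 1: lattice operations.* If $b,b'$ are likely, there are $b^\vee,b^\wedge$ within $C\ell$ of $b\vee b'$ and $b\wedge b'$ such that
$$p(b^\vee)\,p(b^\wedge)\ge\lambda^{-C}p(b)\,p(b').\tag{5.5}$$
Give $(\sigma,j)$ the probability of $\sigma$ under $\mu$ translated by $ju$. This weight is log-supermodular, and $\{\psi=b\}$ has mass $p(b)$.

Suppose $\sigma$, $\sigma'$ and $\sigma\vee\sigma'$ satisfy Lemma 5 and Proposition 2. The domain of $\sigma\vee\sigma'$ contains $D\cup D'$. The "$+$" sites along its step lie in $D\cup D'$ or in hulls, so by (H) they are within $\ell+1$ of $D\cup D'$. Hence $\psi(\sigma\vee\sigma')$ is within $C\ell$ of $\psi(\sigma)\vee\psi(\sigma')$. The same holds for minima. The four functions theorem gives (5.5), since the excluded configurations have negligible mass.

*Step 2: midpoints.* Add a constant to $b'$ so that the two lowest values of $b'-b$ are opposite, and apply (5.5). Up to errors $C\ell$, the sum is preserved modulo constants, and the new difference $|b'-b|$ takes one value fewer. After $k_0$ repetitions we obtain a point within $C\ell$ of $(b+b')/2$ with $p\ge\lambda^{-C}\sqrt{p(b)p(b')}$.

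*Step 3: likely segments.* The laws of two of our steps differ by a vertical translation of size at least $A/2$. By monotonicity, the corresponding means of $\psi$ differ by at least $cA$. So for each pair of indices there is a likely $b$ in which these two coordinates differ by $cA$.

The values of $b-a$ then have a gap of length $c'A$ separating the two indices. Apply (5.5) to $a$ and $b-t\mathbf 1$, with $t$ in this gap. We get likely points within $C\ell$ of every point of a segment of length $c'A$ and direction $\mathbf 1_S$, where $S$ separates the pair.

Choose each time a pair not yet separated. This produces at least $r=\lfloor\log_2k_0\rfloor$ segments whose directions are linearly independent modulo $\mathbf 1$.

*Step 4: counting.* Use Step 2 to average $2^j$ points: one near each segment, and all others equal to $a$. For a large constant $j$, the result has $p\ge p(a)/L$. Varying the points along the segments gives $(cA/\lambda^2)^r$ results that are distinct modulo $\mathbf 1$. Hence $p(a)\le L(C\lambda^2/A)^r$.

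There are $L^{o(1)}$ choices of $a$ and of the layers, and at most $L^{C_d}$ balls. Take $k_0$ large. ∎

## 6. Fractional translations of the interface

Fix $N$, and $k_0$ as in Proposition 3. We write $O(L^{-\infty})$ for a quantity smaller than any prescribed power of $L$, once $N$ is large enough. We use the following consequence of Markov's inequality.

**(M)** Suppose that, under a multivalued map of a countable probability space, each point has at most $e^{o(\ell)}$ preimages. Then w.o.p. no image of the sample has more than $e^\ell$ times its mass. Moreover, w.o.p. no image with at least a quarter of its mass lies in a given negligible set.

### 6.1. Skeletons and swapping

The *skeleton* $X$ of $\sigma$ is the spin configuration obtained by erasing the contours of all small clusters. Let $w(X)$ be its probability. Call $X$ *tame* if, given $X$, the existence of an $\ell$-bad site is negligible. The skeleton is tame w.o.p.

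To *swap* two configurations on a set $V$, add to $V$ all components of the union of their hulls that meet $V$, and exchange the spins on the enlarged set. Suppose the skeletons agree near the boundary of this set. Then the swap preserves the total bond energy, moves small clusters intact, and is invertible.

**Lemma 6.** Let $X,X'$ be tame, and let $|j|$ and the diameter of $V$ be at most $\Theta^{16}$. Suppose $X=\tau^jX'$ within distance $2\ell$ of $\partial V$. Exchange $X$ and $\tau^jX'$ on $V$, and translate the second result back. If this gives skeletons $X_1,X_2$, then
$$w(X_1)\,w(X_2)\ge(1-1/L)\,w(X)\,w(X').$$

*Proof.* Swap $\sigma$ and $\tau^j\sigma'$, where $\sigma,\sigma'$ are independent with the given skeletons, and use (H). The total field term changes by at most $\kappa\Theta^C=o(1/L)$. ∎

We also need to cut through active sites. Given $V$ and $\rho$, let $\mathcal Z$ be the set of active sites of $X$ within distance $\rho$ of $\partial V$. For $|j|\le\rho/4$, let $X_V^j$ equal $\tau^jX$ on $V$ and $X$ elsewhere, except that we write a checkerboard on the $2\rho$-neighbourhood of $\mathcal Z$. The checkerboard keeps the cut pieces connected. So $X^j_V$ is a skeleton in both our uses: when $\rho\ge m_*$, and when only clusters of diameter at least $\lambda^3$ are cut.

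**Lemma 7.** Let $\rho\ge C_dt$. Suppose that, given $X$, with probability at least $1/2$ there is no $t$-bad site within distance $5\rho$ of $\partial V$. Then
$$w(X_V^1)\,w(X_V^{-1})\ge e^{-C(1+|\mathcal Z|)\rho^d}\,w(X)^2 .$$

*Proof.* Take two such configurations $\sigma,\sigma'$ with skeleton $X$. Erase their small clusters within distance $3\rho$ of $\mathcal Z$. Swap $\sigma$ and $\tau\sigma'$ on $V$, translate the second back, and write the checkerboards.

By (H), the boundary of the swapped set is within $t$ of $\partial V$. There $X=\tau X$, except near $\mathcal Z$. So weight and information are lost only within distance $4\rho$ of $\mathcal Z$. ∎

### 6.2. Nodes, links and gates

We now reveal so much that only two kinds of variables remain in the skeleton. These are the heights of certain rigid pieces, and two-state gates on the strands joining them. Put $r=\Theta^{12}$, $R=\Theta^{13}\lambda^2$ and $W=C_1R$, with $C_1$ large.

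**Anchors.** Each active site of $X$ outside the satellites is declared an *anchor*, independently with probability $\Theta^{-13}$. The lexicographically first site of each satellite is also an anchor. For an anchor $\iota$ of height $h_\iota$, we observe its layer, its coordinate $x_1$, and
$$Y_\iota=h_\iota+\Theta\,G_\iota,\qquad Y'_\iota=h_\iota+\Theta^3G'_\iota,$$
where $G_\iota,G'_\iota$ are independent standard Gaussians. Its *observed position* is the one with height $Y'_\iota$.

**Links and nodes.** The *tube* is the union of the balls of radius $2R$ around the observed positions. Divide each half of the cylinder into slabs $\{jW\le\xi<(j+1)W\}$. These are well defined on $\mathbb G$ because $W$ divides $Q$.

Consider a component of the intersection of the tube with a slab that avoids the planes $x_1=\pm P/4$. If possible, choose by a fixed rule a sub-slab of width $3r$ in the middle third of the slab, at distance at least $r$ from the observed anchors of the component. The part of the component in this sub-slab is a *link*.

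The *nodes* are the components of the rest of the tube, where parts of one slab component on the same side of its link are identified. A link with both ends in one node is absorbed into it. All of this depends only on the observed positions.

**Gates.** Divide the middle third of each link into windows of width $\lambda^3$, and put $\rho_0=(\log\lambda)^3$. Each window independently receives a uniformly random *label*. It consists of a line $\{\xi=c\}$ in the middle third of the window, two distinct integers $n_0,n_1\le\rho_0^{2d}$, and two operations $o_0,o_1$.

An operation translates the part of the link beyond the line, by $e_2$ for $o_0$ and by $-e_2$ for $o_1$. It then writes prescribed spin patterns in balls of radius at most $\rho_0$ around the active sites of the strip $\{|\xi-c|\le\rho_0\}$, listed lexicographically. Only the inner half of the strip is rewritten. There are $\Theta^{o(1)}$ labels.

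The window is a *gate with value $s\in\{0,1\}$* if:

- the strip has $n_s$ active sites, and has $n_{1-s}$ after $o_s$;
- $o_{1-s}$ undoes $o_s$;
- in both states, the active sites of the strip belong to clusters of diameter at least $\lambda^2$.

Windows are positioned relative to the true position of an anchor in the left node, shifted by the values of the preceding gates. They thus move with the skeleton. Switching one gate affects neither the others nor the satellites.

**Classes.** The *class* of an anchored skeleton consists of all those obtained by translating nodes vertically and switching gates, consistently along each link. We require that the numbers $h_\iota-Y'_\iota$ lie in some interval of length $\Theta^4$, and we read the tube in the frame shifted accordingly.

We use this definition when the skeleton satisfies that requirement and, in all members, every active site is within $R$ of an anchor. Pieces move by less than $2r$ relative to one another, so they cannot collide. In every other case, the class consists of the vertical translates alone. Classes form a partition, and each is invariant under $\tau$. We discard nodes and links without active sites. The *offset* $a_\alpha$ of a node $\alpha$ is the height of its first anchor.

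Let $\mathcal D$ consist of the observed positions, the labels and the class. Let $\pi$ be the conditional law given $\mathcal D$ and $Y$.

Call $\mathcal D$ *regular* if some member of the class satisfies Lemma 5(a),(c), the satellite bound in (d), Propositions 2 and 3, and the following. Each active site is within $R/2$ of an anchor, each ball of radius $R$ has at most $C\lambda^2$ anchors, and $|h_\iota-Y'_\iota|\le\Theta^4/4$. This has probability $1-O(L^{-N})$. **Statements made w.o.p. are from now on restricted to regular $\mathcal D$.**

Locally there are at most $k_0$ steps, each crossing the slabs transversally, and at most $\ell/m=\lambda^{1-2\delta}$ satellites. Hence:

- A node meets at most $C\lambda^{1-2\delta}$ cubes of side $R$, and has at most $\lambda^4$ anchors and $\lambda$ links.
- At distance more than $\lambda R$ from the planes $x_1=\pm P/4$, every slab component is cut by a link. A node there has at most $C$ links.
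- W.o.p., in a ball of radius $\Theta^{15}$, a strip of $\xi$-width $t\ge\ell$ has at most $Ct$ active sites of $X$.

### 6.3. The nodes are almost free

Put $J=\lambda^{1-\delta/2}$. A node is *in range* if $|h_\iota-Y_\iota|\le\Theta\lambda$ for all its anchors.

**Proposition 4.** Let $\mathcal N$ be a set of at most $CJ$ nodes, determined by $\mathcal D$. Condition $\pi$ on the other offsets and, optionally, on the gates of links not attached to $\mathcal N$. W.o.p. the resulting law of $(a_\alpha)_{\alpha\in\mathcal N}$ has negligible mass out of range. In range, it has density $1+O(\Theta^{-1})$ with respect to the product measure proportional to $\exp(-\sum_\iota(h_\iota-Y_\iota)^2/2\Theta^2)$.

*Proof.* Let $q(a)$ be the law of the offsets given $\mathcal D$ and the optional gates, but not given $Y$. Take two conditionally independent skeletons $X,X'$ with the same sampled offsets $a$, and consider a link attached to $\mathcal N$.

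*Step 1: the copies differ at many gates.* Group the windows in consecutive pairs. In at least half of the pairs, each window has a line whose strip contains at most $C\rho_0$ active sites, and, given $X$, the $\lambda^4/2$-neighbourhood has no $m_0$-bad site with probability at least $1/2$. This follows from the strip count and Lemma 5(e).

Apply Lemma 7 with $t=m_0$ and $\rho=C_dm_0$. For $V$ take the $\lambda^3$-neighbourhood of the active sites of the link, cut off by the two lines. One of $X_V^{\pm1}$ has weight at least $\Theta^{-o(1)}w(X)$. With probability $\Theta^{-o(1)}$, the two labels describe exactly this change. The two counts in a label are distinct because the checkerboard has many more than $\rho_0$ sites.

Labels are independent. So w.o.p. at least $\Theta^{11}$ pairs can each be switched, keeping the offsets, at a cost of at most a factor $\Theta$ in weight.

Fix $X'$, and let $D'$ be the number of pairs on which $X$ and $X'$ differ. For $j\le2\Theta^6$, switching a pair on which they agree gives
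$$\mathbb P(D'=j)\le\frac{2\Theta(j+1)}{\Theta^{11}}\,\mathbb P(D'=j+1)+\text{negligible}.$$
Iterating, $D'\ge\Theta^6$ w.o.p.

*Step 2: the difference is a random walk bridge.* The gates at which the copies differ define a sequence of signs with sum zero. Its partial sums are the vertical displacement of $X$ relative to $X'$ along the link.

Transposing two consecutive opposite signs is an exchange as in Lemma 6. It changes the weight of the pair by a factor $1+O(1/L)$, provided all four skeletons are tame. A permutation is a product of at most $r^2$ transpositions. Stopping at the first non-tame pair shows that meeting one is negligible.

Hence, outside a negligible event and up to a factor $1+O(\Theta^C/L)$, the signs are uniformly permuted, independently on different links.

*Step 3: reflection.* A uniform bridge of length $2j$ fails to reach $+1$ with probability $1/(j+1)$. So, with probability at least $1-C\lambda\Theta^{-6}$, the displacement reaches $+1$ on every link of a given node $\alpha$.

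Cut each link at the first such place, coming from its far end. Apply Lemma 6, with $j=1$, to the region around $\alpha$. This is an injective map to pairs with offsets $a+\mathbf 1_\alpha$ and $a-\mathbf 1_\alpha$. The product of the anchor probabilities is unchanged. The Gaussian factors of $Y'$ lose at most $\exp(-\lambda^4\Theta^{-6})$. Thus, w.o.p., for all $\alpha\in\mathcal N$,
$$\log q(a+\mathbf 1_\alpha)+\log q(a-\mathbf 1_\alpha)-2\log q(a)\ge-\Theta^{-5}.\tag{6.1}$$

*Step 4: flatness.* There are $e^{o(\ell)}$ vectors $a'$ that differ from $a$ only on $\mathcal N$, and by at most $\Theta^3$. By (M), w.o.p. all of them have $q(a')\le e^\ell q(a)$, and those with $q(a')\ge q(a)/4$ satisfy (6.1).

Let $a'$ be within $4\Theta\lambda$ of $a$, with $q(a')\ge q(a)/2$. Suppose $\log q$ increases by $\Theta^{-2.4}$ in a unit step from $a'$. By (6.1), it increases by at least half as much in each of the next $\Theta^{2.6}/2$ steps in that direction. The total exceeds $2\ell$, a contradiction.

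By (6.1) again, all unit increments at $a'$ are at most $2\Theta^{-2.4}$ in absolute value. By induction, $q(a')/q(a)=1+O(\Theta^{-1})$ throughout this box. Conditioning on $Y$ multiplies $q$ by the Gaussian factors. ∎

### 6.4. Decay of correlations and a sum rule

Given a site $x$, let $\mathcal N_0$ consist of the nodes within distance $R$ of $x$ and the ends of the links within that distance. Let $\mathcal N_i$ be the nodes at graph distance $i$ from $\mathcal N_0$. The *cell* of $x$ is $\mathcal N_0\cup\dots\cup\mathcal N_J$. It has at most $CJ$ nodes and lies well inside the ball $B_x$ of radius $\Theta^{14}$.

The *exterior variables* are the offsets outside the cell, the gates of links not attached to it, and the spins outside $B_x$. An *observable at $x$* is either $\sigma_x$, or $h_\iota-Y_\iota$ for an anchor observed at $x$.

Let $N_i$ be the number of anchors with $x_1=i$. Put $\varsigma=\Theta^{-2}+\Theta^{-6}$ and
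$$\Psi_i=\kappa M_i+\varsigma\sum_{\iota:\,x_1(\iota)=i}h_\iota,\qquad\Psi=\sum_i\Psi_i .$$
Tilting $\pi$ by $e^{t\Psi}$ amounts to adding $t$ to $g$, $Y$ and $Y'$. Classes are invariant under $\tau$. So for an integer $j$, the tilted measure $\pi_j$ is the translate $\tau^j\pi$.

**Lemma 8.** W.o.p. the following holds. Let each of $\pi',\pi''$ be obtained from some $\pi_j$, $0\le j\le J$, by restricting the cell to be in range and multiplying by a density $1+O(\Theta^{-1/2})$. Suppose $d\pi'/d\pi''$ depends only on exterior variables. Then $\pi'(F)-\pi''(F)=O(L^{-\infty})$ for every observable $F$ at $x$.

*Proof.* Sample the offsets under both measures from the outside inwards. By Proposition 4, given the offsets farther out, the two laws on $\mathcal N_i$ are within variation distance $C\Theta^{-1/2}$. Here we use that a shift by $j\le J$ changes the product measure by at most $\lambda^C/\Theta$. Thus we can make the offsets agree on some $\mathcal N_i$ with $1\le i\le J$, except with probability $(C\Theta^{-1/2})^J$ plus a negligible term. This is $O(L^{-\infty})$.

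At the first agreement, complete the two samples independently. Swap them on a set containing $x$, the inner nodes and the gates of their links. Its boundary can be chosen to meet the skeletons only in the rigid margins next to $\mathcal N_i$, where they agree. By (H), w.o.p. the swap preserves the joint weight and exchanges the two values of $F$. ∎

Take the densities $1$ and $1+F'/\Theta$. For every function $F'$ of the exterior variables with $|F'|\le1$, we obtain
$$\operatorname{Cov}_\pi(F,F')=O(L^{-\infty}).\tag{6.2}$$

**Proposition 5.** W.o.p., $\operatorname{Cov}_\pi(\Psi_i,\Psi)=2\kappa n+\varsigma N_i+O(L^{-\infty})$ for all $i$.

*Proof.* Let $F$ be an observable at $x$. Let $\Psi'$ consist of the terms of $\Psi$ coming from the spins in $B_x$ and the anchors of the cell, with $h_\iota$ replaced by $h_\iota-Y_\iota$. In range, $|\Psi'|\le\Theta^{-0.9}$.

Let $\varphi(t)$ be the mean of $F$ under $\pi$, restricted to the range and tilted by $e^{t\Psi'}$. This function is analytic and bounded by $\Theta^2$ on the disc $|t|\le\Theta^{0.8}$. Let $c_0,\dots,c_J$ be the coefficients of Lagrange differentiation at $0$, so that $\sum_jc_j=0$, $\sum_jjc_j=1$ and $\sum_j|c_j|\le3^J=L^{o(1)}$. By Cauchy's estimate,
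$$\varphi'(0)=\sum_jc_j\varphi(j)+O\big(\Theta^2(CJ\Theta^{-0.8})^J\big).$$
By Lemma 8, $\varphi(j)=\pi_j(F)+O(L^{-\infty})$. By (6.2), $\varphi'(0)=\operatorname{Cov}_\pi(F,\Psi)+O(L^{-\infty})$.

Sum over the observables that make up $\Psi_i$, neglecting sites with $|z|>L^4$. Since $\pi_j$ is a translate, $\pi_j(\Psi_i)=\pi(\Psi_i)+j(2\kappa n+\varsigma N_i)$. The claim follows. ∎

Let $v:\mathbb Z_P\to\mathbb R$ with $|v|\le k$. Replace $g$ by $g+tv$, and centre both observations of each anchor at $h_\iota-tv(x_1(\iota))$. Let $\mathcal W_t$ be the unnormalized density of $(\mathcal D,Y)$, with total mass $Z(g+tv)$. Put $S_v=\partial_t\log\mathcal W_t$. At $t=0$,
$$\partial_t^2\log Z=\operatorname{Var}(S_v)+\mathbb E\,\partial_t^2\log\mathcal W_t,\qquad\partial_t^2\log\mathcal W_t=\operatorname{Var}_\pi\Big(\sum_iv_i\Psi_i\Big)-\sum_iv_i^2(2\kappa n+\varsigma N_i).$$
These variables have moments bounded by fixed powers of $L$, so irregular data contribute $O(L^{-\infty})$. Proposition 5 yields
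$$\partial_t^2\log Z(g+tv)\big|_{t=0}=\operatorname{Var}(S_v)-\frac12\,\mathbb E\sum_{i,i'}\operatorname{Cov}_\pi(\Psi_i,\Psi_{i'})(v_i-v_{i'})^2+O(L^{-\infty}).\tag{6.3}$$

## 7. Proof of Proposition 1

In this section $m_*=\lambda^2$, so w.o.p. there are no satellites.

*Step 1: constant profiles.* The function $\partial_\theta\log Z(\theta)$ is periodic, and odd by spin flip symmetry. By (6.3) with $v=1$, its derivative is at least $-O(L^{-\infty})$. So both it and $\log Z(\theta)$ are $O(L^{-\infty})$. By invariance in $x_1$, the whole gradient of $\log Z$ at a constant profile is $O(L^{-\infty})$. Also $\Phi(g)=-\log Z(g)+O(L^{-\infty})$.

*Step 2: a gentle ramp.* Let $b=kL^\varepsilon$, $g=\theta+ag_b$ and $v=g_b$. Suppose $g$ is admissible. By (6.2), only pairs of observables at distance at most $2\Theta^{14}$ matter in (6.3), and only those within $Cb$ columns around the ramps.

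By (5.2), (5.4) and Lemma 5(c), these columns contain at most $Cnb$ anchors w.o.p. Pairs of spins contribute at most $\kappa^2L^4nb\,\Theta^C\le nb\,\Theta^C$ to the sum of covariances. Since $v$ has slope at most $k/b$,
$$\partial_a^2\log Z(\theta+ag_b)\ge-\Theta^Cnk^2/b=-o(nk).$$
Thus $\Phi=o(nk)$ as long as $\Phi\le nk$. By continuity in $a$, we get $\Phi(\theta+g_b)=o(nk)$.

*Step 3: the steep ramp.* For an integer $j$, $\mu_j(M_i)=2nj$. By monotonicity, whenever $|g|\le k+1$,
$$|\partial_{g(i)}\log Z|=\kappa\,|\mu_g(M_i)-2ng(i)|\le C\kappa nk .$$
Since $\sum_i|g_k(i)-g_b(i)|\le Ckb$ and $\kappa kb=L^{-\varepsilon}$, we have $\Phi(\theta+g_k)=o(nk)$. **Hence $\theta+g_k$ is admissible.**

*Step 4: the steps stay flat.* Under $\mu^0$, consider in each layer the arc from the first visit to column $-2k$ to the last visit to column $2k$. W.o.p. these arcs have length at most $C_dk$, so there are at most $e^{C_dnk}$ such families.

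By Lemma 4(a) and the choice of $\beta_0$, w.o.p. they have at most $nk/1000$ vertical edges in total. All layers have the same law. So a given arc has vertical variation at most $k/20$ with probability at least $0.95$.

The map $\sigma_x\mapsto-\sigma_{-x}$ preserves $\mu^0$. Hence the step crosses column $0$ at height at least $-1$ with probability at least $1/2-o(1)$. Therefore, with probability at least $0.4$, $D$ contains the rectangle
$$\mathcal R=\{|x_1|\le2k,\ -k\le z\le-k/10\}.$$
Consequently $\mu^0(\bar\sigma_S)\ge-1/2$ for every square $S\subset\mathcal R$ of side $ck$.

By (5.3), under $\mu^{\theta_1}$ w.o.p. every such square has $\bar\sigma_S\ge-3/4$, and so meets $D$. By (G), $\Lambda'$ lies below all the steps. Its "$-$" spins are then enclosed by contractible contours. Lemma 5(b) and (H) conclude the proof. ∎

## 8. Proof of Theorem 2

Now $m_*=m$ and $\mu=\mu^\theta$. Take $v=1$ in (6.3) and integrate over a period in $\theta$. The left side integrates to zero, so
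$$\int_0^1\operatorname{Var}(S_1)\,d\theta=O(L^{-\infty}).$$
Moreover,
$$\partial_\theta\mu^\theta(f)=\mathbb E\operatorname{Cov}_\pi(f,\Psi)+\operatorname{Cov}(\pi(f),S_1).$$
The last term is at most $\operatorname{Var}(S_1)^{1/2}$ and is included in $e(\theta)$.

Let $I_x=\sum_{|y-x|\le2\Theta^{15}}\mu(\nabla_yf)$. We write $E\lesssim I_x$ for $E\le L^{o(1)}I_x+O(L^{-\infty})$. Summing over $x$, it suffices to prove that, for each observable $F$ at $x$,
$$\mathbb E\,|\operatorname{Cov}_\pi(f,F)|\lesssim I_x .\tag{8.1}$$
If $B_x$ misses $\Lambda$, this is (6.2). So we may assume that $x$ is near $\Lambda$, where nodes have boundedly many links.

### 8.1. Small changes

A *block* is a union of at most $\lambda^{1-3\delta/2}$ grid cubes of side $\lambda^{5\delta}$, within distance $\Theta^{15}$ of $x$. There are $L^{o(1)}$ blocks.

**Lemma 9.** Suppose $\sigma$ and $\sigma'$ both have laws at most $L^{o(1)}\mu$, and w.o.p. differ only inside a block, which may be random. Then $\mathbb E|f(\sigma)-f(\sigma')|\lesssim I_x$.

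*Proof.* Let $\mu_B$ denote conditional expectation given the spins outside $B$. Up to a negligible term, the left side is at most $L^{o(1)}\sum_B\mu|f-\mu_Bf|$.

A block has at most $\lambda^{1+1/(4d)}$ sites. So some grid of mesh $\lambda^{1/(2d)}$ cuts $o(\lambda)$ of its bonds. Order the sites one mesh cell at a time. Each initial segment is then joined to the rest of $B$ by $o(\lambda)$ bonds.

Exchange two independent samples of $\mu_B$ site by site in this order. The product of their weights changes by a factor at most $e^{o(\lambda)}$. This canonical path argument gives $\mu|f-\mu_Bf|\le L^{o(1)}\sum_{y\in B}\mu(\nabla_yf)$. ∎

Call a set *thin* if it is covered by $C\lambda^{1-2\delta}$ of these cubes. Consider two configurations with laws at most $L^{o(1)}\mu$. By (H) and Lemma 5(d), w.o.p. a swap on a thin set changes them only inside a block.

Swapping two conditionally independent copies on $\{x\}$ therefore gives
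$$\mathbb E\,|\operatorname{Cov}(f,\sigma_x\mid X)|\lesssim I_x.\tag{8.2}$$

Next, put $\bar f(X)=\mu(f\mid X)$. Let $X_1,X_2$ be random skeletons with laws at most $L^{o(1)}w$ that differ on a thin set. Take independent configurations with these skeletons and swap them on a neighbourhood of that set. This is a weight-preserving bijection, so it turns a sample given $X_1$ into a sample given $X_2$. Hence
$$\mathbb E\,|\bar f(X_1)-\bar f(X_2)|\lesssim I_x .\tag{8.3}$$

### 8.2. Shifting a long piece

Let $\rho=\lambda^{4\delta}$.

**Lemma 10.** Let $\mathcal V$ be a fixed family of $L^{o(1)}$ subsets of $B_x$. W.o.p., $w(X_V^{\pm1})\ge L^{-o(1)}w(X)$ for all $V\in\mathcal V$ that satisfy the hypothesis of Lemma 7 with $t=m$ and have $|\mathcal Z|\le C\rho$.

*Proof.* Put $\Omega=C\rho^{d+1}=o(\lambda)$. For $2^i\le\lambda^{2\delta}$, let $w_i$ be the probability of the configurations with skeleton $X_V^{-2^i}$ that have no $m$-bad site outside $V$ at distance between $C(i+1)m$ and $\rho/2$ from it. The proof of Lemma 7 gives
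$$w(X_V^1)\,w_0\ge e^{-\Omega}w(X)^2.$$

Take two configurations counted in $w_i$. Translate the second by $-2^ie_2$, and swap them on $V$ thickened by $C(i+3/2)m$. Translate back and repair near $\mathcal Z$, so that the skeletons become $X_V^{-2^{i+1}}$ and $X$. The first result is counted in $w_{i+1}$. Thus $w_{i+1}\,w(X)\ge e^{-\Omega}w_i^2$, and
$$w_i/w(X)\ge\big(e^{-\Omega}w_0/w(X)\big)^{2^i}.$$
The maps $X\mapsto X_V^j$ are $L^{o(1)}$-to-one. By (M), w.o.p. $w_i\le e^\ell w(X)$. Taking $2^i$ of order $\lambda^{2\delta}$ gives $w_0\le L^{o(1)}w(X)$. This proves the claim for $X_V^1$. The other sign is symmetric. ∎

An *elementary move* switches two gates of a link and shifts the part between them by $\pm e_2$. Alternatively, it switches one gate on each link of a node and shifts the enclosed part.

**Lemma 11.** Let $X,X^*$ have laws at most $Cw$ and differ by an elementary move in the cell of $x$. Then $\mathbb E|\bar f(X)-\bar f(X^*)|\lesssim I_x$.

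*Proof.* Let $U$ be a neighbourhood, of radius between $R/20$ and $R/10$, of the grid cubes of side $R/100$ that meet the moving part. Near each switched gate, cut $U$ off by a line $\{\xi=c\}$ within distance $t_0=\lambda^{1+3\delta}$. Sweep $U$ by the sets $V_j=U\cap\{\xi\le c_j\}$, with $c_{j+1}-c_j\le2t_0$. The sets that can arise form a family of size $\exp(C\lambda^{1-2\delta}\log\Theta)=L^{o(1)}$.

Each line has $t_0$ possible positions. Most of them have at most $C\rho$ active sites within distance $\rho$. By Lemma 5(d), a fraction at most $C\rho\ell/(mt_0)=o(1)$ pass within $5\rho$ of an $m$-bad site, and the same bound holds on average given $X$. The radius of $U$ is chosen in the same way. So w.o.p. we can choose the $V_j$ so that Lemma 10 applies to all of them.

The skeletons $X_{V_j}^{\pm1}$, with the sign of the move, then have laws at most $L^{o(1)}w$. Together with $X$ and $X^*$ they form a chain of length $\Theta^C$.

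Consecutive members differ only near the active sites of boundedly many strips of width $Ct_0$. Such a set is thin. Indeed, there are at most $\lambda^{1-2\delta}$ satellites, of total size at most $\ell$, and each cube meeting another cluster has at least $c\lambda^{5\delta}$ active sites nearby. Apply (8.3) along the chain. ∎

### 8.3. Proof of (8.1)

Let $\mathcal O$ denote the exterior offsets and gates. By (8.2) and (6.2), it suffices to show that
$$\mathbb E\,|\bar f-\pi(\bar f\mid\mathcal O)|\lesssim I_x .$$
Let $G(a)=\pi(\bar f\mid a,\mathcal O)$, where $a$ denotes the offsets in the cell. Take independent copies $X,X'$ given $(a,\mathcal O)$.

*Gates.* Apply independent uniform permutations to the sign sequences in Step 2 of Proposition 4, one transposition at a time. Each transposition is an elementary move of $X$. Outside a negligible event, each intermediate pair has law at most twice the original one.

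The end point has the same distribution whether we start from $(X,X')$ or from $(X',X)$. Lemma 11 therefore gives
$$\mathbb E|\bar f-G|\le\mathbb E|\bar f(X)-\bar f(X')|\lesssim I_x .\tag{8.4}$$

*Offsets.* Let $\alpha$ be a node of the cell. On each of its links, consider the gate nearest to $\alpha$ at which the copies differ. With probability at least $c$, the displacement just beyond that gate is $+1$ on every link. Exchanging there, as in Step 3 of Proposition 4, changes $X$ by an elementary move that raises $\alpha$.

The map is injective, and the probabilities of $a$ and $a\pm\mathbf 1_\alpha$ are comparable by Proposition 4. We thus get a coupling of mass at least $c$ whose marginals are at most $C\pi(\cdot\mid a,\mathcal O)$ and $C\pi(\cdot\mid a+\mathbf 1_\alpha,\mathcal O)$. By Lemma 11 and (8.4),
$$\mathbb E\,|G(a+\mathbf 1_\alpha)-G(a)|\lesssim I_x.$$

By Proposition 4, up to negligible mass, the law of $a$ given $\mathcal O$ is within a factor $2$ of a product of unimodal laws on intervals of length at most $2\Theta\lambda$. Changing one coordinate at a time,
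$$\mathbb E|G-\pi(G\mid\mathcal O)|\le C\Theta\lambda\sum_\alpha\mathbb E|G(a+\mathbf 1_\alpha)-G(a)|+O(L^{-\infty})\lesssim I_x .$$
With (8.4), this proves (8.1) and Theorem 2. ∎

## 9. Proof of Lemma 2

The *roots* are the sites outside $\Lambda'$, the pinned sites, and the special sites with spin "$+$". Let $\mathcal C$ be the set of sites joined to a root by a "$+$" path. If $\sigma_x=-$, let $V$ be the component of $x$ in the complement of $\mathcal C$, and let $E_V$ be the corresponding event. It says that:

- the outer neighbours of $V$ are joined to roots outside $V$;
- $x$, the inner boundary of $V$ and the special sites of $V$ are "$-$".

Write $\partial V$ for the bond boundary, and $\sigma^V$ for $\sigma$ flipped on $V$. Since $h_0=o(1/L)$, flipping gives $\nu(E_V)\le e^{-\beta|\partial V|}$.

By monotonicity and Peierls' argument for the uniform field $-h_0$, the diameter of $V$ is less than $\lambda^2/2$ w.o.p. There are at most $C_d^t$ such sets with $|\partial V|=t$. Indeed, the outer boundary and the boundary of each hole are connected. Each hole surrounds a pinned site or the single special site nearby, and each enclosed pinned site lies in a hole.

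For large $\beta_0$, we may therefore discard all $V$ with $|\partial V|>C_d\lambda/\beta$, at a cost $L^{-2d-2}$. At most $L^{1/4}$ sets remain.

Let $\nu_V$ be $\nu(\cdot\mid E_V)$ with the field $h$ replaced by $-|h|$ inside $V$. It is stochastically below $\nu(\cdot\mid E_V)$, with density at most $2$. After flipping $V$, it dominates $\nu$ conditioned on an increasing event. By the FKG inequality,
$$\nu(f)-\nu(f\mid E_V)\le\nu_V\big(f(\sigma^V)-f(\sigma)\big).$$
Hence
$$\operatorname{Cov}_\nu(f,\sigma_x)\le4\sum_V\nu\big(\mathbf 1_{E_V}|f(\sigma^V)-f(\sigma)|\big)+L^{-2d-2}.$$

Flip the sites of $V$ one at a time, in lexicographic order. From a bond between the flipped and the unflipped part, walk backwards along its axis until leaving $V$. This maps such bonds injectively to bonds of $\partial V$ that have been repaired. So the bond energy never exceeds its initial value, and the weight stays above half its initial value.

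For fixed $V$, each stage of this path is injective. The term indexed by $V$ is thus at most $2\sum_{y\in V}\nu(\nabla_yf)$. Summing over $V$ proves the lemma. ∎

## References

[AD] R. Ahlswede, D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, *Z. Wahrsch. Verw. Gebiete* 43 (1978).

[AK] R. Aharoni, U. Keich, A generalization of the Ahlswede–Daykin inequality, *Discrete Math.* 152 (1996).

[BM] T. Bodineau, F. Martinelli, Some new results on the kinetic Ising model in a pure phase, *J. Stat. Phys.* 109 (2002).

[CMST] P. Caputo, F. Martinelli, F. Simenhaus, F. L. Toninelli, "Zero" temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion, arXiv:1007.3599.

[El] R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).

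[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).

[GG] S. Ganguly, R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

[La] H. Lacoin, Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension, arXiv:1102.3466.

[Li] I. M. Lifshitz, Kinetics of ordering during second-order phase transitions, *Soviet Phys. JETP* 15 (1962).

[LL] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[LMST] E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality, *J. Eur. Math. Soc.* 15 (2013).

[MM] A. Messager, S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet, *J. Stat. Phys.* 17 (1977).

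[MT] F. Martinelli, F. L. Toninelli, On the mixing time of the 2D stochastic Ising model with "plus" boundary conditions at low temperature, arXiv:0905.3040.

[Mu] K. Murota, *Discrete Convex Analysis*, SIAM, 2003.

[RS] Y. Rinott, M. Saks, Correlation inequalities and a conjecture for permanents, *Combinatorica* 13 (1993).

[Sh] S. Sheffield, *Random Surfaces*, Astérisque 304, 2005.

[Su] N. Sugimine, A lower bound on the spectral gap of the 3-dimensional stochastic Ising models, *J. Math. Kyoto Univ.* 42 (2002).

[vdB] J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, *Comm. Math. Phys.* 152 (1993).
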